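\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{\varepsilon}
\newcommand{\Av}{\mathbf{Av}}
\newcommand{\Bad}{\mathbf{Bad}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A Determinantal Union Bound]{A Determinantal Union Bound and Sharp Conditions on Resonant Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider finitely many resonant sets in $\R^N$, each the preimage of an arbitrary measurable subset of $\R$ under a linear form. Let $w_\lambda$ be their densities and $P_\lambda$ the orthogonal projections onto their normal directions. We prove that the points avoiding all of them have density at least $\det(I-\sum w_\lambda P_\lambda)$ whenever this operator is positive definite. It follows that the sets cannot cover the space if the total density of each subfamily is smaller than its rank, and this threshold is sharp. Among the applications, a random unimodular lattice in $\R^n$ avoids any symmetric Borel set of volume $V<2(n-1)$ with probability at least $(1-\frac{V}{2(n-1)})^{n-1}$. This strengthens the Minkowski--Hlawka theorem by the factor $n-1$. Moreover, every $(4p+2)$-edge-connected graph has a circular $(2+1/p)$-flow, which is best possible for $p\ge5$.
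\end{abstract}

\maketitle

\section{Introduction and Main Result}

\subsection{Introduction}
A linear form $x\in\R^N$ is badly approximable if it stays outside the slabs $|q\cdot x-p|\le c|q|^{-N}$, for some $c>0$ and all integer $p$ and $q\neq0$. More generally, given a family $\F$ of \emph{resonant sets}, $\Bad(\F)$ consists of the points which avoid suitable neighborhoods of all its members, scaled by a common \emph{approximation constant}.

Weil \cite{Weil} gave conditions on $\F$ under which $\Bad(\F)$ is winning for the game of Schmidt \cite{Schmidt66}. In his Euclidean examples the conditions say that, in each ball, the resonant sets of the relevant size lie in one hyperplane or in a controlled number of them. These few hyperplanes can then be avoided. The qualitative theory has since been developed much further. In particular, weighted badly approximable vectors and matrices are now known to be hyperplane absolute winning \cite{BNY,Wu}.

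In this paper we study the quantitative question underneath these results. \emph{How large may the resonant sets be if many of them have to be avoided at once?} The usual tool is the union bound, which allows total density $1$. The local lemma allows more when each set interacts with few others, and Peres and Schlag \cite{PS} adapted it to sets of very different sizes. Neither tool helps when all sets have the same size and each form depends on all the variables.

We show that in this situation every independent direction can absorb total density $1$. The hypothesis involves only the densities of the sets and the linear dependencies of the forms. It involves no arithmetic, no regularity of the sets and no bound on the number of interactions.

The method has several ancestors. Finding an uncovered point by optimizing a quadratic function is the idea of Bang's solution of the plank problem \cite{Bang}. Ball \cite{Ball} adapted it to lattice packings of Euclidean balls, and for periodic slabs the existence part of our Theorem \ref{Determinant} should be regarded as a form of the Bang--Ball argument. Measuring the set of minimizers by the gradient map is the Alexandrov--Bakelman--Pucci method, see \cite{Cabre}. Our choice of inner product is the radial isotropic position of Barthe \cite{Barthe} and Forster \cite{Forster}. What we add is the determinantal bound for arbitrary measurable sets, the resulting rank condition, and the applications.

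\subsection{Illustration of the main result}
For measurable sets $E\subset\R$ and $U\subset\R^N$, define the upper and lower uniform densities
\[
d^+(E)=\limsup_{T\to\infty}\,\sup_{a\in\R}\frac{|E\cap[a,a+T]|}{T},\qquad
d^-(U)=\liminf_{T\to\infty}\,\inf_{a\in\R^N}\frac{|U\cap(a+[0,T]^N)|}{T^N}.
\]
Let $\Lambda$ be a finite index set. For $\lambda\in\Lambda$ let $\ell_\lambda$ be a nonzero linear form on $\R^N$ and let $E_\lambda\subset\R$ be measurable. We write $\F=(\Lambda,\ell_\lambda,E_\lambda)$, call $w_\lambda=d^+(E_\lambda)$ the \emph{weight} of the resonant set $\ell_\lambda^{-1}(E_\lambda)$, and put
\[
\Av(\F)=\{x\in\R^N:\ \ell_\lambda(x)\notin E_\lambda\text{ for all }\lambda\in\Lambda\}.
\]
For $J\subset\Lambda$, let $\rk(J)$ be the dimension of the span of $\{\ell_\lambda:\lambda\in J\}$. The following theorem combines Theorem \ref{Determinant} and Lemma \ref{Position}.

\begin{theorem}\label{Main}
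Let $0<\theta<1$ and suppose that
\[
\sum_{\lambda\in J}w_\lambda\le\theta\,\rk(J)\qquad\text{for all }J\subset\Lambda .
\]
Then $d^-(\Av(\F))\ge(1-\theta)^N$. In particular, if the resonant sets cover $\R^N$, then some nonempty subfamily has total weight at least its rank.
\end{theorem}

The bound is attained for every $N$ and $\theta$. For $N=1$ it is the union bound. For the three forms $x$, $y$, $x+y$ and periodic sets, the last assertion gives the sumset inequality $|A+B|\ge\min(1,|A|+|B|)$ for nonempty open subsets of the circle. Two of the examples from Section \ref{Apps} show its strength in high dimension.

The first concerns the space $X_n$ of unimodular lattices in $\R^n$, with its invariant probability measure $\mu$. The Minkowski--Hlawka theorem provides a lattice with no nonzero point in a given symmetric set of volume less than $2$.

\begin{theorem}\label{Hlawka}
Let $n\ge2$ and let $B=-B\subset\R^n$ be a Borel set of volume $V<2(n-1)$. Then
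\[
\mu\{L\in X_n:\ L\cap B\subset\{0\}\}\ \ge\ \Big(1-\frac{V}{2(n-1)}\Big)^{n-1}.
\]
\end{theorem}

For general symmetric sets, the best earlier result known to us is that of Schmidt \cite{Schmidt63}, which allows volume about $n\log2$ in high dimension. Ball \cite{Ball} reached $2(n-1)\zeta(n)$ for the Euclidean ball, for which Klartag \cite{Klartag} has since obtained the order $n^2$. For fixed $V$ and $n\to\infty$, our bound tends to the Poisson value $e^{-V/2}$ of Rogers \cite{Rogers}.

The second example comes from graph theory. A \emph{circular $r$-flow} on a finite oriented multigraph $G$ is a real flow $f$ with $1\le|f(e)|\le r-1$ on every edge. Let $\phi(G)$ be the infimum of the possible $r$.

\begin{theorem}\label{Flows}
If $G$ is $k$-edge-connected and $k\ge3$, then
\[
\phi(G)<2+\frac4{k-2}.
\]
In particular, every $(4p+2)$-edge-connected graph has a circular $(2+\frac1p)$-flow.
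\end{theorem}

Jaeger conjectured that edge-connectivity $4p$ suffices, see \cite{Jaeger}. Thomassen \cite{Thomassen} proved that some function of $p$ suffices. The best previous bound for general $p$ known to us is $6p$, due to Lov\'asz, Thomassen, Wu and Zhang \cite{LTWZ}. Han, Li, Wu and Zhang \cite{HLWZ} disproved the conjecture, and showed that $4p+1$ does not suffice when $p\ge5$. Hence \emph{for every $p\ge5$ the optimal edge-connectivity is exactly $4p+2$}.

The rank condition gives nothing beyond the union bound in one variable. So our results do not address the logarithm in the theorem of Peres and Schlag, nor the corresponding question for dissociated sets of integers discussed in \cite{YGKB}.

\medskip
\noindent\emph{Outline of the paper.}
In Section \ref{Conditions} we formulate a geometric and a combinatorial condition on the family (Subsection \ref{Framework}). We prove the determinantal bound under the first (Subsection \ref{Strategy}), reduce the second to the first (Subsection \ref{Rank}), and pass to countable families on tori (Subsection \ref{Tori}). Section \ref{Apps} verifies the conditions for examples from number theory, dynamical systems and graph theory.

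\section{Conditions on Resonant Sets}\label{Conditions}

\subsection{The framework}\label{Framework}
Let $\F=(\Lambda,\ell_\lambda,E_\lambda)$ be a finite family as above. Given an inner product on $\R^N$, let $P_\lambda$ be the orthogonal projection onto the line $(\ker\ell_\lambda)^\perp$. Inequalities between self-adjoint operators are meant in the sense of quadratic forms. We consider two conditions.

\begin{itemize}
\item[(P)] The operator $I-\sum_{\lambda\in\Lambda}w_\lambda P_\lambda$ is positive definite.
\item[(R$_\theta$)] We have $\sum_{\lambda\in J}w_\lambda\le\theta\rk(J)$ for every finite $J\subset\Lambda$.
\end{itemize}

Condition (P) depends on the inner product, while (R$_\theta$) and $\Av(\F)$ do not. Multiplying $\ell_\lambda$ and $E_\lambda$ by the same nonzero number changes neither the resonant set, nor $w_\lambda$, nor $P_\lambda$.

\subsection{The determinantal bound}\label{Strategy}
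We subtract from $|x|^2/2$ a potential which makes the function strictly concave in the normal direction on each resonant set. Its minima then have to avoid these sets. The potential is mild enough on average that there are many minima, after tilting by linear functions.

\begin{theorem}\label{Determinant}
If \textnormal{(P)} holds for some inner product, then
\[
d^-(\Av(\F))\ \ge\ \det\Big(I-\sum_{\lambda\in\Lambda}w_\lambda P_\lambda\Big).
\]
\end{theorem}

\begin{proof}
After rescaling, $\ell_\lambda=\langle u_\lambda,\cdot\rangle$ for unit vectors $u_\lambda$, so that $P_\lambda x=\langle u_\lambda,x\rangle u_\lambda$. Put $w'_\lambda=(1+\e)(w_\lambda+\e)$, where $\e>0$ is so small that
\[
A=I-\sum_\lambda w'_\lambda P_\lambda
\]
is positive definite.

\emph{The potential.}
Choose $T_0$ such that each $E_\lambda$ meets every interval of length $T_0$ in measure at most $(w_\lambda+\e)T_0$. On each interval $[iT_0,(i+1)T_0)$, $i\in\Z$, add a nonnegative constant to $(1+\e)\mathbf 1_{E_\lambda}$ so that the integral over this interval becomes $w'_\lambda T_0$. This defines a bounded measurable function $g_\lambda$ with
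\begin{equation}\label{Majorant}
g_\lambda\ge(1+\e)\mathbf 1_{E_\lambda}\ge0 .
\end{equation}
Let $G_\lambda(t)=\int_0^tg_\lambda$ and $\psi_\lambda(t)=\int_0^tG_\lambda$. The functions $G_\lambda(t)$ and $w'_\lambda t$ are nondecreasing and agree at the multiples of $T_0$. Hence they differ by at most $w'_\lambda T_0$. Define
\[
\Psi(x)=\tfrac12|x|^2-\sum_\lambda\psi_\lambda(\langle u_\lambda,x\rangle).
\]
This function is $C^1$, and its gradient
\[
\nabla\Psi(x)=x-\sum_\lambda G_\lambda(\langle u_\lambda,x\rangle)\,u_\lambda
\]
is Lipschitz. With $C_0=T_0\sum_\lambda w'_\lambda$ we have
\begin{equation}\label{Gradient}
|\nabla\Psi(x)-Ax|\le C_0,\qquad \Psi(x)\ge\tfrac12\langle Ax,x\rangle-C_0|x| .
\end{equation}
Let $\mathcal C$ be the closed set
\[
\mathcal C=\{x:\ \Psi(z)\ge\Psi(x)+\langle\nabla\Psi(x),z-x\rangle\text{ for all }z\in\R^N\}.
\]

\emph{Almost every point of $\mathcal C$ avoids the resonant sets.}
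By Lebesgue's differentiation theorem and Fubini's theorem, for almost every $x$ each $G_\lambda$ is differentiable at $\langle u_\lambda,x\rangle$ with derivative $g_\lambda(\langle u_\lambda,x\rangle)$. At such a point $\nabla\Psi$ is differentiable, with derivative
\[
H(x)=I-\sum_\lambda g_\lambda(\langle u_\lambda,x\rangle)P_\lambda\ \le\ I,
\]
and $\Psi$ has the corresponding second order Taylor expansion. If in addition $x\in\mathcal C$, then $H(x)\ge0$. All terms of the sum are positive semidefinite, so for every $\lambda$
\[
0\le\langle H(x)u_\lambda,u_\lambda\rangle\le1-g_\lambda(\langle u_\lambda,x\rangle).
\]
By \eqref{Majorant} this forces $\langle u_\lambda,x\rangle\notin E_\lambda$. Therefore
\begin{equation}\label{Contact}
x\in\Av(\F)\quad\text{and}\quad0\le\det H(x)\le1\qquad\text{for almost every }x\in\mathcal C .
\end{equation}

\emph{The set $\mathcal C$ is large.}
Let $\Omega$ be a cube of side $T$. Let $\Omega'$ be the set of points of $\Omega$ at distance more than $C_0\|A^{-1}\|$ from its complement, and let $y\in A\Omega'$. By \eqref{Gradient}, the function $\Psi-\langle y,\cdot\rangle$ tends to infinity at infinity. So it attains its minimum at some point $x$. Then $\nabla\Psi(x)=y$ and $x\in\mathcal C$. Moreover $|x-A^{-1}y|\le C_0\|A^{-1}\|$ by \eqref{Gradient}, so $x\in\Omega$. Thus
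\[
A\Omega'\subset\nabla\Psi(\mathcal C\cap\Omega).
\]
For a Lipschitz map $\Phi:\R^N\to\R^N$ and a measurable set $S$, the area formula \cite[Section 3.3]{EG} gives $|\Phi(S)|\le\int_S|\det D\Phi|$. Together with \eqref{Contact}, this yields
\[
\det A\cdot|\Omega'|\ \le\ \int_{\mathcal C\cap\Omega}|\det H(x)|\,dx\ \le\ |\Av(\F)\cap\Omega| .
\]
As $T\to\infty$ we have $|\Omega'|/|\Omega|\to1$, uniformly in the position of $\Omega$. Hence $d^-(\Av(\F))\ge\det A$. Letting $\e\to0$ finishes the proof.
\end{proof}

\subsection{The rank condition}\label{Rank}
We now use the freedom to choose the inner product. The next lemma is an approximate form of radial isotropic position \cite{Barthe,Forster}, and we include its proof.

We use Edmonds' description of the matroid polytope \cite{Edmonds}. It states that a vector $z\in[0,\infty)^\Lambda$ with $\sum_{\lambda\in J}z_\lambda\le\rk(J)$ for all $J$ is a convex combination of indicator vectors of linearly independent subfamilies.

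\begin{lemma}\label{Position}
Let $\F$ be finite and satisfy \textnormal{(R$_\theta$)}, $\theta>0$. For every $\delta>0$ there is an inner product on $\R^N$ for which $\sum_\lambda w_\lambda P_\lambda\le(\theta+\delta)I$.
\end{lemma}

\begin{proof}
Adding forms with $E_\lambda=\emptyset$ preserves (R$_\theta$), so we may assume $\rk(\Lambda)=N$. Apply Edmonds' theorem to $w/\theta$ and extend each independent subfamily to a basis. This gives a convex combination $p=\sum_B\pi_B\mathbf 1_B$ of indicator vectors of bases $B\subset\Lambda$ such that $w_\lambda\le\theta p_\lambda$ for all $\lambda$.

Regard the forms as column vectors, and for $t\in\R^\Lambda$ put
\[
Q_t=\sum_\lambda e^{t_\lambda}\ell_\lambda\ell_\lambda^T,\qquad
F(t)=\log\det Q_t-\sum_\lambda p_\lambda t_\lambda .
\]
Let $D_B\neq0$ be the determinant of the basis $B$, and let $t(B)=\sum_{\lambda\in B}t_\lambda$. By the Cauchy--Binet formula,
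\[
\det Q_t=\sum_BD_B^2\,e^{t(B)}\ \ge\ \big(\min_BD_B^2\big)\exp\big(\max_Bt(B)\big).
\]
Since $\max_Bt(B)\ge\sum_B\pi_Bt(B)=\sum_\lambda p_\lambda t_\lambda$, the smooth function $F$ is bounded below. Given $\eta>0$, the function $F(t)+\eta\sqrt{1+|t|^2}$ therefore has a minimum. At this point $t$ we have $|\nabla F(t)|\le\eta$. This means that the numbers
\[
p'_\lambda=e^{t_\lambda}\,\ell_\lambda^TQ_t^{-1}\ell_\lambda
\]
satisfy $|p'_\lambda-p_\lambda|\le\eta$.

Take the inner product $\langle x,y\rangle=x^TQ_ty$. Then $\ell_\lambda=\langle v_\lambda,\cdot\rangle$ with $v_\lambda=Q_t^{-1}\ell_\lambda$, and $p'_\lambda=e^{t_\lambda}\langle v_\lambda,v_\lambda\rangle$. For every $x$,
\[
x=Q_t^{-1}Q_tx=\sum_\lambda e^{t_\lambda}\langle v_\lambda,x\rangle v_\lambda=\sum_\lambda p'_\lambda P_\lambda x .
\]
Hence
\[
\sum_\lambda w_\lambda P_\lambda\le\theta\sum_\lambda(p'_\lambda+\eta)P_\lambda\le\theta(1+\eta|\Lambda|)\,I,
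\]
and it remains to take $\eta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $0<\delta<1-\theta$. For the inner product of Lemma \ref{Position}, all eigenvalues of $I-\sum w_\lambda P_\lambda$ are at least $1-\theta-\delta$. Theorem \ref{Determinant} gives $d^-(\Av(\F))\ge(1-\theta-\delta)^N$, and we let $\delta\to0$. If every nonempty subfamily has total weight smaller than its rank, then (R$_\theta$) holds for some $\theta<1$, since $\Lambda$ is finite. This proves the last assertion.
\end{proof}

\begin{remark}
To see that both theorems are sharp, let each form be one of the coordinate functions. Choose the sets belonging to each coordinate to be $1$-periodic and pairwise disjoint, of total density $\theta$. Then (R$_\theta$) holds, $\sum w_\lambda P_\lambda=\theta I$ for the standard inner product, and $\Av(\F)$ has density exactly $(1-\theta)^N$. For $\theta=1$ the sets can be chosen to cover $\R^N$.
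\end{remark}

\subsection{Countable families on tori}\label{Tori}
Let $\T=\R/\Z$, and write $|\cdot|$ also for the Haar probability measure on a torus. We identify $(\T^m)^N$ with the $m\times N$ matrices modulo $1$. The targets may now have any dimension $m\geq 1$.

\begin{proposition}\label{Torus}
Let $\Lambda$ be countable, let $s_\lambda\in\Z^N\setminus\{0\}$, and let $E_\lambda\subset\T^m$ be Borel sets of measure $w_\lambda$. If the vectors $s_\lambda$ and the weights $w_\lambda$ satisfy \textnormal{(R$_\theta$)} with $0<\theta<1$, then
\[
\big|\{X\in(\T^m)^N:\ Xs_\lambda\notin E_\lambda\text{ for all }\lambda\}\big|\ \ge\ (1-\theta)^N .
\]
\end{proposition}

\begin{proof}
By continuity of the measure along decreasing sequences, we may assume that $\Lambda$ is finite. By outer regularity we may assume that the $E_\lambda$ are open, at the cost of an arbitrarily small increase of $\theta$. An open set is an increasing union of finite unions of boxes. So we may finally assume that each $E_\lambda$ is a finite union of boxes. The set $U\subset(\T^m)^N$ in the statement is then Jordan measurable.

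Choose $\omega\in\R^m$ with rationally independent coordinates. By the Kronecker--Weyl theorem, the set $E'_\lambda=\{t\in\R:t\omega\bmod\Z^m\in E_\lambda\}$ has $d^+(E'_\lambda)=w_\lambda$. For $x\in\R^N$, the matrix $X=\omega x^T$ satisfies $Xs_\lambda=(s_\lambda\cdot x)\,\omega$. Thus $X\in U$ if and only if $x\in\Av(\F')$, where $\F'=(\Lambda,\ x\mapsto s_\lambda\cdot x,\ E'_\lambda)$. The matrices $\omega x^T$ equidistribute in $(\T^m)^N$ as $x$ ranges over large cubes. Hence $|U|\ge d^-(\Av(\F'))$, and Theorem \ref{Main} applies.
\end{proof}

\section{Applications}\label{Apps}

In each example it remains to name the forms and to compare weights with ranks.

\medskip
\noindent\textbf{I. Examples from Number Theory.}

\subsection{Systems of affine forms}
For $q\in\Z^n\setminus\{0\}$ let $E_q\subset\T^m$ be a Borel set, for instance a ball with an arbitrary center depending on $q$. The union bound shows that some matrix $X$ satisfies $Xq\notin E_q$ for all $q$, provided that $\sum_q|E_q|<1$. We can allow the sum to be $n$ times larger.

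\begin{theorem}
Suppose that $|E_q|$ depends only on the maximum norm of $q$, and that $\Sigma=\sum_q|E_q|<n$. Then the $m\times n$ matrices $X$ modulo $1$ with $Xq\notin E_q$ for all $q\neq0$ have measure at least $(1-\Sigma/n)^n$.
\end{theorem}

\begin{proof}
We may assume $\Sigma>0$. Use the standard inner product, and let $P_q$ be the projection onto $\R q$. The operator $\sum_q|E_q|P_q$ commutes with all signed permutations and has trace $\Sigma$. So it equals $(\Sigma/n)I$. If $J$ spans the subspace $W$, with orthogonal projection $P_W$, then
\[
\sum_{q\in J}|E_q|\le\sum_q|E_q|\tr(P_WP_q)=\frac\Sigma n\dim W .
\]
Hence Proposition \ref{Torus} applies with $\theta=\Sigma/n$.
\end{proof}

\subsection{Lattices avoiding a given set}
Put $N=n-1$. For $h>0$ let $\e=h^{-1/N}$, and for $x\in\T^N$ consider the unimodular lattice
\[
L_{h,x}=\{(\e v,\ h(z+v\cdot x)):\ v\in\Z^N,\ z\in\Z\}.
\]
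As $x$ varies, these lattices form an expanding translate of a closed horosphere. We use the standard consequence of mixing that, for uniformly distributed $x$, the law of $L_{h,x}$ converges weakly to $\mu$ as $h\to\infty$; see \cite[Proposition 2.2.1]{KM}.

\begin{proof}[Proof of Theorem \ref{Hlawka}]
Write $K(B)=\{L\in X_n:L\cap B\subset\{0\}\}$. Assume first that $B$ is a symmetric finite union of bounded open boxes with sides parallel to the axes. Fix $\theta$ with $V/(2N)<\theta<1$.

For $\xi\in\R^N$, let $b(\xi)$ be the length of $\{t:(\xi,t)\in B\}$. Choose one vector $v$ from each pair $\pm v$ in $\Z^N\setminus\{0\}$, and set
\[
E_v=\{t\bmod1:\ (\e v,ht)\in B\},\qquad w_v=|E_v|\le\e^Nb(\e v).
\]
For large $h$, the nonzero lattice vectors with $v=0$ lie outside $B$. By the symmetry of $B$, we then have $L_{h,x}\in K(B)$ if and only if $v\cdot x\notin E_v$ for all chosen $v$.

We verify (R$_\theta$) for large $h$. The function $b$ is Riemann integrable with integral $V$, so
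\[
\sum_vw_v\le\tfrac12\,\e^N\sum_{v\in\Z^N}b(\e v)=\tfrac V2+o(1)\le\theta N .
\]
This deals with the subfamilies of rank $N$. A proper subspace of $\R^N$ contains $O(\e^{-(N-1)})$ integer vectors $v$ with $b(\e v)\ne0$, uniformly in the subspace. Indeed, some coordinate of its vectors is determined by the others. Each of these vectors has weight $O(\e^N)$. So a nonempty subfamily of smaller rank has total weight $O(\e)\le\theta$.

By Proposition \ref{Torus}, the set of $x$ with $L_{h,x}\in K(B)$ has measure at least $(1-\theta)^N$ for all large $h$. The set $K(B)$ is closed because $B$ is open. Weak convergence therefore gives $\mu(K(B))\ge(1-\theta)^N$. Now let $\theta$ decrease to $V/(2N)$.

A symmetric open set is an increasing union of sets of the kind just treated. The corresponding sets $K(\cdot)$ decrease, so the bound holds for all symmetric open sets. Finally, a symmetric Borel set lies in symmetric open sets of volume arbitrarily close to $V$.
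\end{proof}

Applied to a dilate of a convex body, the theorem gives the following.

\begin{corollary}
The lattice packing density of every centrally symmetric convex body in $\R^n$ is at least $2(n-1)2^{-n}$.
\end{corollary}

\medskip
\noindent\textbf{II. Examples from Dynamical Systems.}

\subsection{Matrices and separated sets}
In \cite{BFK} and \cite{Weil} one looks for points $x$ whose images $M_jx$ stay away from given separated sets, under growth conditions on the matrices $M_j$. For finitely many matrices we obtain the optimal constant. No growth condition is needed, the constant is independent of the dimension, and \emph{every} coordinate avoids its target.

\begin{theorem}\label{Matrices}
Let $M_1,\dots,M_k\in GL(N,\R)$ and $0<c<\frac1{2k}$. For $1\le j\le k$ and $1\le i\le N$, let $Z_{j,i}\subset\R$ be a $\tau_{j,i}$-separated set, where $\tau_{j,i}>0$. Then the points $x$ with
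\[
\dist\big((M_jx)_i,\,Z_{j,i}\big)>c\,\tau_{j,i}\qquad\text{for all }j,i
\]
have lower uniform density at least $(1-2ck)^N$.
\end{theorem}

\begin{proof}
The forms are the rows of the matrices. The closed $c\tau$-neighborhood of a $\tau$-separated set has weight at most $2c$. Any subfamily $J$ contains at least $|J|/k$ rows of one matrix, and these are independent. So (R$_\theta$) holds with $\theta=2ck$.
\end{proof}

The example $M_j=I$, $Z_{j,i}=\Z+j/k$ shows that neither the range of $c$ nor the density can be improved. For integer vectors, compactness of the torus gives the endpoint.

\begin{corollary}
Let $S\subset\Z^N$ be a union of $k$ linearly independent sets, and let $\gamma_s\in\R$ for $s\in S$. Then some $x\in\T^N$ satisfies $\dist(s\cdot x-\gamma_s,\Z)\ge\frac1{2k}$ for all $s\in S$.
\end{corollary}

This is an analogue for the circle, with the optimal constant, of the Alon--Jaeger--Tarsi problem on nowhere-zero vectors over finite fields; compare \cite{NPT}.

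\subsection{The Bernoulli shift over the circle}
The group $\Z^d$ acts on $\T^{\Z^d}$ by shifts. A finitely supported function $f:\Z^d\to\Z$ defines the equivariant endomorphism $(f\ast x)_a=\sum_bf(b)x_{a-b}$.

\begin{theorem}
Let $f_1,\dots,f_k$ be nonzero, and let $E_1,\dots,E_k\subset\T$ be open sets with $\sum_j|E_j|<1$. Then there is $x\in\T^{\Z^d}$ with $(f_j\ast x)_a\notin E_j$ for all $j$ and all $a\in\Z^d$.
\end{theorem}

\begin{proof}
Each condition defines a closed set, so by compactness it suffices to satisfy finitely many of them. These involve finitely many variables. For fixed $j$ the forms $x\mapsto(f_j\ast x)_a$ are linearly independent, because the ring of Laurent polynomials has no zero divisors. If a subfamily $J$ contains $n_j$ forms of type $j$, its weight is therefore
\[
\sum_jn_j|E_j|\le\Big(\sum_j|E_j|\Big)\max_jn_j\le\Big(\sum_j|E_j|\Big)\rk(J).
\]
Now apply Proposition \ref{Torus}.
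\end{proof}

The local lemma would require $\sum|E_j|$ to be small in terms of the supports of the $f_j$. Here the supports play no role.

\medskip
\noindent\textbf{III. Examples from Graph Theory.}

\subsection{Circular flows}
Let $G=(V,E)$ be a connected oriented multigraph with at least one edge and no bridge. Its real flows form a vector space of dimension $N=|E|-|V|+1$. Each edge $e$ defines the nonzero linear form $\ell_e(f)=f(e)$ on this space.

For $J\subset E$, let $\kappa(J)$ be the number of components of $G-J$. The flows vanishing on $J$ are the flows of $G-J$, and they form a space of dimension $|E|-|J|-|V|+\kappa(J)$. Hence
\[
\rk(J)=|J|-\kappa(J)+1 .
\]
Put $a^*(G)=\max_{J\ne\emptyset}|J|/\rk(J)$.

\begin{proposition}\label{FlowBound}
We have $\phi(G)\le2a^*(G)$.
\end{proposition}

\begin{proof}
Let $0<c<1/(2a^*(G))$, and give every edge the set $\Z+[-c,c]$, of weight $2c$. Then (R$_\theta$) holds with $\theta=2c\,a^*(G)<1$. By Theorem \ref{Main} there is a real flow $f$ with $\dist(f(e),\Z)>c$ for all $e$.

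The incidence matrix of $G$ is totally unimodular. So the nonempty polytope of flows $g$ with $\lfloor f(e)\rfloor\le g(e)\le\lceil f(e)\rceil$ for all $e$ contains an integer point $g$. Then $c<|f(e)-g(e)|<1-c$ for all $e$, and $(f-g)/c$ is a circular $(1/c)$-flow. Let $c$ increase to $1/(2a^*(G))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Flows}]
Let $J\subset E$ be nonempty. If $\kappa(J)\ge2$, then at least $k$ edges of $J$ leave each component of $G-J$, so $|J|\ge k\kappa(J)/2$. Thus $\kappa(J)-1<2|J|/k$, and this also holds when $\kappa(J)=1$. It follows that
\[
\rk(J)>\Big(1-\frac2k\Big)|J| .
\]
Since there are finitely many $J$, we get $a^*(G)<k/(k-2)$. Proposition \ref{FlowBound} gives $\phi(G)<2k/(k-2)=2+4/(k-2)$. For $k=4p+2$ the right side is $2+1/p$. A circular $r$-flow is also a circular $r'$-flow for every $r'\ge r$, which proves the last assertion.
\end{proof}

\begin{remark}
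For $k=3$, $5$ and $6$ the theorem gives $\phi<6$, $\phi<10/3$ and $\phi<3$. The bound $\phi\le6$ is Seymour's theorem \cite{Seymour}, and $\phi\le3$ for $k=6$ is due to \cite{LTWZ}. The strict inequality $\phi<3$ was obtained in \cite{LiTWZ} for $k=8$.

The bound $\phi<6$ extends to all bridgeless graphs. Indeed, if $\{e,e'\}$ is an edge cut, then a flow on $G/e$ extends to a flow on $G$ with $|f(e)|=|f(e')|$, and one argues by induction. Tutte's $3$-flow and $5$-flow conjectures do not follow.
\end{remark}

\subsection{Circular colorings}
Let $G=(V,E)$ be a loopless graph with at least one edge. Its circular chromatic number $\chi_c(G)$ is the infimum of the numbers $1/c$ for which some $x\in\T^V$ puts adjacent vertices at distance at least $c$. Its fractional arboricity $a(G)$ is the maximum of $|E(H)|/(|V(H)|-1)$ over the connected subgraphs $H$ with at least one edge.

\begin{theorem}
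We have $\chi_c(G)\le2a(G)$. In particular, a planar graph of girth at least $g\ge3$ satisfies $\chi_c<2+4/(g-2)$.
\end{theorem}

\begin{proof}
Take the forms $x_u-x_v$ for the edges $uv$, each with the set $\Z+[-c,c]$. A connected set of edges on $h$ vertices has rank $h-1$, and rank is additive over components. So (R$_\theta$) holds with $\theta=2c\,a(G)$, and Theorem \ref{Main} applies whenever $c<1/(2a(G))$.

By Euler's formula, a connected planar graph on $h$ vertices with girth at least $g$ is either a tree or has at most $g(h-2)/(g-2)$ edges. Hence $a(G)<g/(g-2)$ in the planar case.
\end{proof}

Equality holds in the first bound for all complete graphs and all odd cycles. Since $\chi_c(G)\le2+1/p$ is equivalent to the existence of a homomorphism to the cycle of length $2p+1$, every planar graph of girth at least $4p+2$ admits such a homomorphism.

\begin{thebibliography}{99}

\bibitem{Ball} K. Ball, \emph{A lower bound for the optimal density of lattice packings}, Internat. Math. Res. Notices (1992), no. 10, 217--221.

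\bibitem{Bang} T. Bang, \emph{A solution of the ``plank problem''}, Proc. Amer. Math. Soc. 2 (1951), 990--993.

\bibitem{Barthe} F. Barthe, \emph{On a reverse form of the Brascamp--Lieb inequality}, Invent. Math. 134 (1998), 335--361.

\bibitem{BNY} V. Beresnevich, E. Nesharim and L. Yang, \emph{$\mathbf{Bad}(w)$ is hyperplane absolute winning}, Geom. Funct. Anal. 31 (2021), 1--33.

\bibitem{BFK} R. Broderick, L. Fishman and D. Kleinbock, \emph{Schmidt's game, fractals, and orbits of toral endomorphisms}, Ergodic Theory Dynam. Systems 31 (2011), 1095--1107.

\bibitem{Cabre} X. Cabr\'e, \emph{Elliptic PDE's in probability and geometry: symmetry and regularity of solutions}, Discrete Contin. Dyn. Syst. 20 (2008), 425--457.

\bibitem{Edmonds} J. Edmonds, \emph{Submodular functions, matroids, and certain polyhedra}, in: Combinatorial Structures and their Applications, Gordon and Breach, 1970, 69--87.

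\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

\bibitem{Forster} J. Forster, \emph{A linear lower bound on the unbounded error probabilistic communication complexity}, J. Comput. System Sci. 65 (2002), 612--625.

\bibitem{HLWZ} M. Han, J. Li, Y. Wu and C.-Q. Zhang, \emph{Counterexamples to Jaeger's circular flow conjecture}, J. Combin. Theory Ser. B 131 (2018), 1--11.

\bibitem{Jaeger} F. Jaeger, \emph{Nowhere-zero flow problems}, in: Selected Topics in Graph Theory 3, Academic Press, 1988, 71--95.

\bibitem{Klartag} B. Klartag, \emph{Lattice packing of spheres in high dimensions using a stochastically evolving ellipsoid}, arXiv:2504.05042.

\bibitem{KM} D. Kleinbock and G. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2, 171 (1996), 141--172.

\bibitem{LiTWZ} J. Li, C. Thomassen, Y. Wu and C.-Q. Zhang, \emph{The flow index and strongly connected orientations}, European J. Combin. 70 (2018), 164--177.

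\bibitem{LTWZ} L. M. Lov\'asz, C. Thomassen, Y. Wu and C.-Q. Zhang, \emph{Nowhere-zero 3-flows and modulo $k$-orientations}, J. Combin. Theory Ser. B 103 (2013), 587--598.

\bibitem{NPT} J. Nagy, P. P. Pach and I. Tomon, \emph{Additive bases, coset covers, and non-vanishing linear maps}, arXiv:2111.13658.

\bibitem{PS} Y. Peres and W. Schlag, \emph{Two Erd\H{o}s problems on lacunary sequences: chromatic number and Diophantine approximation}, Bull. Lond. Math. Soc. 42 (2010), 295--300.

\bibitem{Rogers} C. A. Rogers, \emph{The number of lattice points in a set}, Proc. London Math. Soc. (3) 6 (1956), 305--320.

\bibitem{Schmidt63} W. M. Schmidt, \emph{On the Minkowski--Hlawka theorem}, Illinois J. Math. 7 (1963), 18--23.

\bibitem{Schmidt66} W. M. Schmidt, \emph{On badly approximable numbers and certain games}, Trans. Amer. Math. Soc. 123 (1966), 178--199.

\bibitem{Seymour} P. D. Seymour, \emph{Nowhere-zero 6-flows}, J. Combin. Theory Ser. B 30 (1981), 130--135.

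\bibitem{Thomassen} C. Thomassen, \emph{The weak 3-flow conjecture and the weak circular flow conjecture}, J. Combin. Theory Ser. B 102 (2012), 521--529.

\bibitem{Weil} S. Weil, \emph{Schmidt games and conditions on resonant sets}, arXiv preprint, 2012.

\bibitem{Wu} C. Wu, \emph{$\mathbf{Bad}(\mathbf r;\mathbf s)$ is hyperplane absolute winning}, arXiv:2609.22016.

\bibitem{YGKB} H. Yi, K. Gill, R. Kim and B. Bu, \emph{Barely lonely runners: four to seven speeds and short odd relations}, arXiv:2610.40694.

\end{thebibliography}

\end{document}
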